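\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Theorem}[Lemma]{Theorem}
\newenvironment{Proof}{\noindent{\bf Proof:}}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\ep}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\begin{center}
{\Large\bf On the Kolmogorov--Sinai Entropy\medskip\\
of a Dilute Gas of Hard Spheres\bigskip}\\
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\it Earlier work}: Krylov [K] estimated that a collision in a dilute
gas magnifies a perturbation by the ratio of the mean free path to the
diameter. The entropy per collision should then be logarithmic in the density.
Van Beijeren, Dorfman, Posch and Dellago [BDPD] proposed an expansion
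consisting of this logarithm and a constant. Their simulations confirmed the
coefficient of the logarithm, but contradicted their value for the constant.
Better approximations to the constant are given in [dW] and [dWB]. On the
rigorous side, Sinai and Chernov [SC] showed that at low density the entropy
per volume has a positive thermodynamic limit, and Wojtkowski [W] obtained
explicit lower bounds; see the survey [C2]. To our knowledge it has not been
proved that the constant exists, and no exact expression for it has been given.
The long-time results on the Boltzmann--Grad limit, such as [BGSS] and [DHM],
do not treat the tangent dynamics.

{\small\smallskip\noindent
{[A]} R.K. Alexander, The infinite hard sphere system, thesis, Berkeley, 1975.\\
{[BDPD]} H. van Beijeren, J.R. Dorfman, H.A. Posch, Ch. Dellago,
Phys. Rev. E \textbf{56}, 5272 (1997), arXiv:chao-dyn/9706019.\\
{[BFK]} D. Burago, S. Ferleger, A. Kononenko, Ann. Math. \textbf{147}, 695 (1998).\\
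{[BGSS]} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, Long-time
correlations for a hard-sphere gas at equilibrium, arXiv:2012.03813.\\
{[BLLS]} H. van Beijeren, O.E. Lanford, J.L. Lebowitz, H. Spohn,
J. Stat. Phys. \textbf{22}, 237 (1980).\\
{[C1]} N.I. Chernov, Funct. Anal. Appl. \textbf{25}, 204 (1991).\\
{[C2]} N.I. Chernov, Entropy values and entropy bounds, in: Hard Ball Systems
and the Lorentz Gas, Springer, 2000.\\
{[Ch]} S. Chatterjee, Ann. Probab. \textbf{36}, 1584 (2008).\\
{[DHM]} Y. Deng, Z. Hani, X. Ma, arXiv:2408.07818.\\
{[dW]} A.S. de Wijn, arXiv:nlin/0501001.\\
{[dWB]} A.S. de Wijn, H. van Beijeren, arXiv:1107.1783.\\
{[K]} N.S. Krylov, Works on the Foundations of Statistical Physics,
Princeton, 1979.\\
{[La]} O.E. Lanford, Lecture Notes in Physics \textbf{38}, 1 (1975).\\
{[Ly]} R. Lyons, Combin. Probab. Comput. \textbf{14}, 491 (2005).\\
{[M]} K. Marton, Ann. Probab. \textbf{24}, 857 (1996).\\
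{[S]} H. Spohn, On the integrated form of the BBGKY hierarchy for hard spheres,
note of 1985, arXiv, May 2006.\\
{[SC]} Ya.G. Sinai, N.I. Chernov, Trudy Sem. Petrovsk. \textbf{8}, 218 (1982).\\
{[W]} M. Wojtkowski, Ergodic Theory Dynam. Systems \textbf{8}, 133 (1988).\\
{[ZBD]} R. van Zon, H. van Beijeren, J.R. Dorfman, arXiv:chao-dyn/9909034.\par}

\noindent\rule{\textwidth}{1pt}\bigskip

\noindent We prove that the entropy $h$ of $N$ hard spheres of diameter $a$, in
equilibrium at density $\rho$ in dimension $d\ge2$, satisfies
\[
\frac hN=\frac{\text{collision frequency}}2
\Big[(d-1)\log\frac1{\rho a^d}+B_d+o(1)\Big]\qquad(\rho a^d\to0),
\]
and we give an exact formula for $B_d$. The error is uniform over all systems
at least as large as the mean free path, so the thermodynamic limit may be
taken first. This is Theorem \ref{main}.

The entropy produced in one collision depends on the graph of earlier
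collisions over arbitrarily long times, including the collisions which former
partners have had since. To control this graph we use the idea of Spohn [S]:
inclusion--exclusion over the collisions between a group of particles and the
rest, with the terms bounded by the equilibrium flux. Restarting such an
expansion by stationarity goes back to [BLLS] and [BGSS]. From [BGSS] we also
take the integration over translations of colliding groups. The passage from a
local limit of graphs to a determinant has a precedent in [Ly].

The spheres have mass one and move on a cubic torus of side $L$. We set the
temperature equal to one and take $1/\rho a^{d-1}$ as unit of length. The
diameter is then $\ep=\rho a^d$, and
\begin{equation}\label{scal}
N\ep^{d-1}=L^d .
\end{equation}
We assume $L\ge1$. Limits are taken along an arbitrary sequence of such systems
with $\ep\to0$. Constants depend on neither $\ep$ nor $L$.

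We write $x_j=(q_j,p_j)$. The phase space of $n$ spheres is $\Gamma_n$, and
$T^{(n)}_t$ is their flow, which is defined almost everywhere [A]. Let $M$ be
the standard Maxwellian and $\mu(dx)=L^{-d}M(p)\,dq\,dp$. Let $P_n$ be
$\mu^{\otimes n}$ conditioned on $\Gamma_n$. We put $P=P_N$, with expectation
$E$, and $h$ is the Kolmogorov--Sinai entropy of $(T^{(N)}_t,P)$. For $n<N$ one
has $\mu^{\otimes(n+1)}(\Gamma_{n+1})\ge(1-C\ep)\mu^{\otimes n}(\Gamma_n)$.
Hence, for small $\ep$,
\begin{equation}\label{dom}
P\le 2^n\,\mu^{\otimes n}\otimes P_{N-n},
\end{equation}
and on $\Gamma_2$ the two-particle marginal of $P$ has density $1+O(\ep)$ with
respect to $\mu^{\otimes2}$.

A collision of the ordered pair $(i,j)$ has the {\it mark} $(t,p,p_*,\omega)$.
Here $p,p_*$ are the incoming momenta of $i,j$, $q_i-q_j=\ep\omega$, and
$u=p-p_*$ satisfies $u\cdot\omega<0$. The outgoing momenta are
$p'=p-(u\cdot\omega)\omega$ and $p_*'=p_*+(u\cdot\omega)\omega$. The special
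flow representation, cf.\ [S, Lemma 2], gives for $G\ge0$ the flux formula
\begin{equation}\label{flux}
\int_{\Gamma_n}dX\sum_{t}G(t,T^{(n)}_{t-}X)
=\ep^{d-1}\int dt\int dp_j\,d\omega\prod_{k\ne j}dx_k\,(u\cdot\omega)_-\,G(t,X).
\end{equation}
The sum is over the collision times of $(i,j)$. On the right
$q_j=q_i-\ep\omega$ and $X\in\Gamma_n$. We set
\[
b=M(p)M(p_*)(u\cdot\omega)_-\,dp\,dp_*\,d\omega .
\]
Each of the four momenta $p,p_*,p',p_*'$ has under $b$ the same marginal,
written $\nu(p)M(p)dp$, and $\nu(p)\le C(1+|p|)$. Let $\bar\nu$ be the mass of
$b$. By (\ref{flux}) the collision frequency of a particle is
$\nu_\ep=\bar\nu(1+O(\ep))$. We denote by $\hat P$ the law of the system seen
from a typical ordered collision, the {\it root}, placed at time $0$. The mark
of the root has density $1+O(\ep)$ with respect to $b/\bar\nu$. Given the
colliding pair, the law of the other spheres is at most $2P_{N-2}$.

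The {\it collision graph} has the collisions as vertices. Its edges, called
{\it legs}, are the free flights between consecutive collisions of a particle.
Consider a window $(t-\delta,t]$, $\delta\le1$. A collision in the window is
{\it isolated} if its two particles have no other collision there. Now prolong
the free flights of two particles backwards from time $t$. A time in the window
at which they are at distance $\ep$ with outgoing momenta is called a {\it
fresh contact}. It has a mark, as a collision does, and every isolated
collision is a fresh contact. Under $\mu^{\otimes2}$ the marks of fresh
contacts have intensity $N^{-1}dt\,b$. Unless stated otherwise $t=0$.

\begin{Lemma}\label{short}
(i) Under $\hat P$, one of the four legs at the root lasts less than $s$ with
probability at most $Cs$.\\
(ii) The expected number of collisions and fresh contacts in a window which are
not isolated collisions is at most $CN\delta^2$.
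\end{Lemma}
\begin{Proof}
Prescribe a path of duration $s$ and speed at most $v$, and let $N-2$ spheres
move under $P_{N-2}$ without interacting with it. The translates of the
trajectory of one sphere which enter the $\ep$-ball around the path have volume
at most $C\ep^{d-1}\int_0^s(v+|p(t)|)dt$. Since $P_{N-2}$ is stationary and
translation invariant, some sphere enters with probability at most $C(1+v)s$.

We apply this to the paths of two further spheres which move, forwards or
backwards, as an isolated pair. Until they first touch the pair, the other
spheres follow $T^{(N-2)}$. So the pair is disturbed within time $s$ with
conditional probability at most $C(1+|p|+|p_*|)s$. Two contacts of the same
pair within time $s$ require a passage around the torus, hence $2|u|s\ge1$.
Integration against $b$ gives (i), and with $s=\delta$ it gives (ii).
\end{Proof}

We need a notion of neighbourhood which anticipates all short sequences of
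collisions that a particle could take part in. At time $0$ each particle emits
a {\it line}, its free trajectory. If two lines reach distance $\ep$ with
incoming momenta, this {\it contact} emits two new lines with the outgoing
momenta and the same labels. The old lines remain available. A {\it
$K$-cascade} is a chronological sequence of at most $K$ contacts in $[0,K]$
with the following properties. Each contact is between lines emitted initially
or earlier in the sequence. The contacts connect all labels that occur. The
particles involved have initial speed at most $K$. Overlaps are ignored, so the
definition applies to every configuration.

Let $\cN_K(i)$ consist of $i$ and the particles which share a $K$-cascade with
$i$, and let $\cX_K(i)=(j,x_j)_{j\in\cN_K(i)}$. Formed from the configuration
at time $t$ it is written $\cX_K(i,t)$. The set $\cN_K(i)$ can only grow when
particles are added, and does not change when particles outside it are removed.
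A $K$-cascade and a $K'$-cascade with a common particle merge into a
$(K+K')$-cascade. Let $\mathcal A_n$, $2\le n\le K+1$, be the set of
$(x_1,\dots,x_n)$ which carry a $K$-cascade involving all $n$ particles, and
let $\mathcal A_1=\Gamma_1$.

\begin{Lemma}\label{vol}
(i) For fixed momenta, the positions in $\mathcal A_n$ have volume at most
$C_KL^d\ep^{(d-1)(n-1)}$. In particular
$\mu^{\otimes n}(\mathcal A_n)\le C_KN^{1-n}$.\\
(ii) The part of $\mathcal A_n$ on which particles $1$ and $2$ have a fresh
contact has $\mu^{\otimes n}$-measure $o(N^{1-n})$.
\end{Lemma}
\begin{Proof}
All lines have speed at most $C_K$, so two lines meet at most $C_K$ times. We
may therefore fix the type of the cascade, i.e.\ for each contact the two lines
and which of their meetings it is. Going through the sequence, exactly $n-1$
contacts join two groups of labels which were not yet connected. The lines
emitted so far in a group depend only on that group and move rigidly when it is
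translated. The relative translations of two groups which produce the joining
contact have volume at most $C_K\ep^{d-1}$. Induction gives (i).

For (ii) let $G_1\ni1$ and $G_2\ni2$ be the groups just before they are joined,
by lines $\ell_1$ and $\ell_2$. Let the fresh contact be at time $-s$, and fix
$s_0>0$. We use the fresh contact in place of the joining contact to integrate
over the relative translation. Then $s\le s_0$ contributes at most
$C_Ks_0N^{1-n}$.

For $s>s_0$ describe $G_2$ by $q_2$, $p_2$ and the positions and momenta
relative to particle $2$. By Galilean invariance the contacts inside $G_2$
depend only on the relative data. Moreover $\ell_2(t)=q_2+tp_2+r(t)$, where $r$
is affine, has bounded slope and depends only on the relative data. Substitute
$q_2=q_1-s(p_1-p_2)-\ep\omega$, for which
$dq_2\le C_K\ep^{d-1}ds\,d\omega$. The joining contact requires that for some
$t\in[0,K]$
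\[
\big|(t+s)p_2-\big(\ell_1(t)-r(t)-q_1+sp_1\big)\big|\le2\ep
\quad\text{on the torus}.
\]
Since $|p_2|\le K$ and $L\ge1$, this puts $p_2$ within distance $2\ep/s_0$ of a
bounded number of curves of length at most $C_{K,s_0}$. We gain the further
factor $C_{K,s_0}\ep^{d-1}$. The later joinings are treated as in (i). Let
$\ep\to0$ and then $s_0\to0$.
\end{Proof}

Any $k$ members of $\cN_K(i)$ lie with $i$ in one $kK$-cascade. Hence all
moments of $|\cN_K(i)|$ are bounded. This holds under $P$, by (\ref{dom}), and
also for up to $2N$ independent particles. In the same way the expected number
of sets which carry a $K$-cascade and contain a fresh contact is $o(N)$.

By a {\it rule} we mean a function of $\cX_K(i)$ which commutes with
translations and relabellings and whose value mentions only labels in
$\cN_K(i)$. It may depend on $\ep$ and $L$.

\begin{Proposition}\label{loc}
There is $\delta_0>0$, depending only on $d$, with the following property. For
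all $K$ and $\eta>0$ there is $K'$ such that, outside an event of probability
$\eta$, both $\cX_K(i,\delta_0)$ and the list of collisions of $i$ in
$[0,\delta_0]$, with marks and partners, are given by a rule applied to
$\cX_{K'}(i)$.
\end{Proposition}
\begin{Proof}
Let $I$ be an $n$-tuple of distinct labels beginning with $i$, and $X_I(s)$ the
true state of these particles. Let $F^I$ be one of the following point
measures.
\begin{itemize}
\item[(a)] The unit mass at $X_I(\delta_0)$ if this point is in $\mathcal A_n$,
and zero otherwise.
\item[(b)] For $n=2$, the sum of the unit masses at the marks of the collisions
of the pair in $[0,\delta_0]$.
\end{itemize}
These measures, for all $I$, determine the data in question. Let $F_0(s,X)$ be
the corresponding measure for $n$ isolated spheres started from $X$ at time
$s$. In case (b) it counts only collisions after $s$. Following the true
trajectory and telescoping, we get the pathwise form of [S, Proposition 1],
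\begin{equation}\label{tel}
F^I=F_0(0,X_I(0))+\sum_s\big[F_0(s,X_I(s+))-F_0(s,X_I(s-))\big].
\end{equation}
The sum is over the collisions between $I$ and its complement in
$(0,\delta_0)$.

The part of this sum due to one outside particle is again additive over
collisions, so the same step applies to it. Accordingly, for
$X\in\Gamma_{n+m+1}$ we run $T^{(n+m+1)}$ from $X$ at time $s$ and put
\[
F_{m+1}(s,X)=\sum_{s'}\big[F_m(s',X'(s'+))-F_m(s',X'(s'-))\big].
\]
Here $X'$ denotes the first $n+m$ particles, and $s'\in(s,\delta_0)$ runs
through the collisions of the last particle. Iteration of (\ref{tel}) yields
\begin{equation}\label{series}
F^I=\sum_{m=0}^{N-n}\sum_{J}F_m(0,X_{IJ}(0)),
\end{equation}
where $J$ runs through the $m$-tuples of distinct labels outside $I$. Each
$F_m$ is a signed sum of unit masses. We call them histories and denote their
number by $|F_m|$.

Let $H$ be the kinetic energy and
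$a_m(s,\beta)=\int e^{-\beta H}|F_m|(s,X)\,dX$. For $\frac14\le\beta\le\frac12$
we apply (\ref{flux}), passing to outgoing momenta in the terms with $s'+$.
This gives
\[
a_{m+1}(s,\beta)\le C\ep^{d-1}\int_s^{\delta_0}ds'\int dX\,e^{-\beta H}
\big(n+m+\sqrt{(n+m)H}\big)|F_m|(s',X).
\]
As in [La] we lower $\beta$ from $\frac12$ to $\frac14$ in $m$ equal steps and
use $\sqrt He^{-\theta H}\le\theta^{-1/2}$. Then
\[
a_m(0,\tfrac12)\le\frac{(C\ep^{d-1}(n+m)\delta_0)^m}{m!}\,\sup_sa_0(s,\tfrac14).
\]
The supremum is at most $C_KL^d\ep^{(d-1)(n-1)}$. In case (a) this follows from
Lemma \ref{vol} and Liouville's theorem, in case (b) from (\ref{flux}). With
(\ref{scal}), (\ref{dom}) and $(n+m)^m\le m!\,e^{n+m}$ we obtain
\begin{equation}\label{geo}
E\sum_{I,J}e^{H(X_{IJ}(0))/2}\,|F_m|(0,X_{IJ}(0))\le C_K(C\delta_0)^m,
\end{equation}
where $C$ depends only on $d$. Choose $\delta_0\le\min(1,1/2C)$. Then there are
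$m_0$ and $H_0$ such that, outside an event of probability $\eta$, no history
with $m>m_0$ or $H>H_0$ occurs.

By [BFK] the number of collisions of $k$ identical spheres in $\mathbb R^d$ is
bounded in terms of $k$. On the torus we subdivide time into intervals during
which no sphere moves by more than $1/10k$, and lift each group of interacting
spheres to $\mathbb R^d$. Thus a history with $m\le m_0$ and $H\le H_0$
contains a bounded number of contacts. In case (a) we append the $K$-cascade
carried by the final state. The result is a $K'$-cascade involving $I\cup J$,
with $K'$ depending only on $K,m_0,H_0$. So the sum (\ref{series}), restricted
to these histories, is a rule applied to $\cX_{K'}(i)$.
\end{Proof}

An ordered collision has four {\it ports}, an incoming and an outgoing one for
each particle. A {\it diagram} $D$ is a finite tree in which every edge joins
an outgoing port of one vertex to an incoming port of another, no port being
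used twice. An {\it embedding} assigns to the vertices different collisions,
each with an ordering, such that the edges become legs. It is determined by the
image of any one vertex.

Let $A$ be a set of unused incoming ports, called {\it tails}. An embedding is
{\it at level $t$} if all its collisions are later than $t$ and each particle
entering through a tail flies freely from time $t$ to that port. We identify
the tail with this particle. If one tail is distinguished, then for each $i$
there is at most one embedding at level $0$ in which this tail is $i$. We say
that it is {\it attached} to $i$.

\begin{Corollary}\label{quasi}
Given $D,A,T$ and $\eta>0$, there is $K$ such that, outside an event of
probability $\eta$, a rule applied to $\cX_K(i)$ decides whether an embedding
with times in $(0,T]$ is attached to $i$, and gives its marks and labels.
\end{Corollary}
\begin{Proof}
We apply Proposition \ref{loc} to successive intervals of length $\delta_0$,
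starting with the last one, and use that $P$ is stationary. For every $\eta'$
we get $K_1$ and a rule which computes from $\cX_{K_1}(j)$ the collisions of
$j$ in $[0,T]$, except with probability $\eta'$. Call $j$ bad if the rule
fails.

The embedding attached to $i$ is found by consulting in turn the lists of at
most $|D|+1$ particles, each a partner of an earlier one. Using the rule for
each of them requires only $\cX_K(i)$ with $K=(|D|+1)K_1$. The answer is
correct unless a leg of a bad particle lies within graph distance $|D|+1$ of
the leg of $i$ at time $0$. Since degrees are bounded, the number of such $i$
is at most $C_D$ times the number of legs of bad particles which meet $[0,T]$.
A particle has at most $T/s+2$ such legs, apart from those which begin in
$[0,T]$ and last less than $s$. By Lemma \ref{short} the failure probability is
therefore at most $C_D((T/s+2)\eta'+CTs)$. Take $s=\sqrt{\eta'}$ and $\eta'$
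small.
\end{Proof}

Let $w$ be a continuous function of the marks with compact support. We put
$\psi_i=w$, evaluated on the embedding attached to $i$, and $\psi_i=0$ if there
is none. Such a function, or the constant $1$, is called a {\it weight}. We
write $\bar\psi(p)=E(\psi_1\,|\,p_1=p)$. The next statement says that the two
particles leaving a collision have independent futures.

\begin{Proposition}\label{chaos}
Fix $\delta$.\\
(i) For weights $\psi,\psi'$ and a bounded function $f$ of the mark,
\begin{equation}\label{fact}
\frac1NE\sum_{(i,j)}f\,\psi_i\psi_j'
=\int_{-\delta}^0dt\int db\;f\,\bar\psi(p')\bar\psi'(p_*')+o(1),
\end{equation}
where the sum is over ordered fresh contacts. The terms in which the two
embeddings share a particle contribute $o(1)$.\\
(ii) Consider the embeddings at level $0$ with marks in a given compact set.
The expected number of those in which two different tails have fresh contacts
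is at most $CN\delta^2+o(N)$, with $C$ independent of $\delta$.
\end{Proposition}
\begin{Proof}
(i) The number of fresh contacts of a particle has a bounded second moment,
under $P$ and under $P^0=\mu^{\otimes N}$. By Corollary \ref{quasi} and the
Schwarz inequality we may replace $\psi,\psi'$ by bounded rules $\Psi,\Psi'$,
with an error $C\sqrt\eta$. If the embeddings given by the rules share a
particle, then $i$ and $j$ lie in one $2K$-cascade. By Lemma \ref{vol}(ii) such
terms contribute $o(1)$.

Next we replace $P$ by $P^0$. Their relative entropy is
$\mathcal H=-\log\mu^{\otimes N}(\Gamma_N)\le CN\ep$. Since $P^0$ is a product,
there is a coupling in which the expected number of differing particles is at
most $(N\mathcal H/2)^{1/2}=o(N)$, see [M]. The set $\cX_K(i)$ is the same in
both configurations unless, in one of them, $i\in\cN_K(l)$ for a differing $l$.
By the moment bounds this affects $o(N)$ labels on average, and the left side
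of (\ref{fact}) changes by $o(1)$. The coupling also shows that
$\bar\Psi(p)=E^0(\Psi_1\,|\,p_1=p)$ differs from $\bar\psi$ by at most
$C\eta+o(1)$ in $L^1(M)$.

It remains to prove that $E^0(\Psi_1\Psi_2'\,|\,x_1,x_2)
-\bar\Psi(p_1)\bar\Psi'(p_2)$ has integral $o(1/N)$ in absolute value over the
fresh contacts of $1$ and $2$. Fix $x_1,x_2$ and take independent copies
$\tilde x_l$, $l\ge3$. Let $X^S$ denote the configuration with $x_l$ replaced
by $\tilde x_l$ for $l\in S$, and $[l]=\{3,\dots,l\}$. Telescoping and
exchanging $x_l$ with $\tilde x_l$ gives, as in [Ch],
\[
\mathrm{Cov}(\Psi_1,\Psi_2')=\tfrac12\sum_{l\ge3}E^0
\big[\Psi_1(X)-\Psi_1(X^{\{l\}})\big]
\big[\Psi_2'(X^{[l-1]})-\Psi_2'(X^{[l]})\big].
\]
Form $\cN_K(1)$ and $\cN_K(2)$ in the pooled configuration of all $2N-2$
particles. The $l$-th product vanishes unless each of the two sets contains
$x_l$ or $\tilde x_l$. If they contain the same one, it lies with $1$ and $2$
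in a $2K$-cascade. By Lemma \ref{vol}(ii) these terms integrate to $o(1/N)$.
Otherwise one set contains $x_l$ and the other $\tilde x_l$. By
exchangeability, the expected number of such $l$ is at most
$CN^{-1}E^0(|\cN_K(1)||\cN_K(2)|\,|\,x_1,x_2)$. Fresh contacts have measure
$O(1/N)$, so by the Schwarz inequality this integrates to $O(N^{-3/2})$.

Finally $E^0(\Psi_1\,|\,x_1)=\bar\Psi(p_1)$ by translation invariance. It
differs from $E^0(\Psi_1\,|\,x_1,x_2)$ by at most
\[
CP^0(2\in\cN_K(1)\,|\,x_1,x_2)+CP^0(2\in\cN_K(1)\,|\,x_1).
\]
The first term integrates to $o(1/N)$ by Lemma \ref{vol}(ii). The second is
$O(1/N)$ uniformly, by Lemma \ref{vol}(i). The same holds for $\Psi'_2$.
Letting $\eta\to0$ after $\ep\to0$ proves (i).

(ii) Let the two tails be $i$ and $k$, with fresh contacts $(i,j)$ and $(k,l)$.
By Lemma \ref{short} we may assume that these are isolated collisions, so
$j\ne l$. Up to an error $\eta N$ we may assume that $k\in\cN_K(i)$ is given by
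a rule. The cases in which $j$ or $l$ belongs to $\cN_K(i)$ contribute $o(N)$
by Lemma \ref{vol}(ii). In the other cases $k$ is unchanged when $j$ and $l$
are removed. We use (\ref{dom}) and integrate first over $x_j$ and $x_l$. Since
$p_i$ and $p_k$ are bounded, this gives $(C\delta/N)^2$. Summation over
$i,j,l$ yields $CN\delta^2$.
\end{Proof}

The limit of the collision graph is the following random tree. The root has
time $0$ and its mark has law $b/\bar\nu$. From a port with momentum $p$ starts
a leg whose duration is exponential with rate $\nu(p)$. It runs forwards in
time from an outgoing port and backwards from an incoming one. It ends in a new
vertex, whose mark has law $b$ conditioned on the momentum at the port of
arrival being $p$. The construction continues independently at the other three
ports. We write $\langle\cdot\rangle$ for the average over this tree.

For a diagram $D$ define a measure on its marks by
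\begin{equation}\label{pi}
\pi_D=\prod_{c}dt_c\,db_c\prod_{\ell}
\frac{\delta(p_\ell^{\rm out}-p_\ell^{\rm in})}{M(p_\ell)}\,
e^{-\nu(p_\ell)\tau_\ell}\,1_{\{\tau_\ell>0\}} .
\end{equation}
Here $c$ runs through the vertices and $\ell$ through the edges, and
$\tau_\ell$ is the duration. Whichever vertex is taken as root, $\pi_D$ is
$\bar\nu\,dt$ times the law of the corresponding part of the tree.

\begin{Proposition}\label{tree}
For every $k$, the ball of radius $k$ around the root is a tree with
$\hat P$-probability tending to one. Its marks converge in law to those of the
random tree.
\end{Proposition}
\begin{Proof}
For a continuous function $g$ of the marks with compact support let
\[
Y(t)=\sum g\,\exp\Big[\sum_{\alpha\in A}\nu(p_\alpha)(t_\alpha-t)\Big].
\]
The sum is over the embeddings of $(D,A)$ at level $t$, and $p_\alpha,t_\alpha$
are momentum and time at the port $\alpha$. We claim that
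\begin{equation}\label{claim}
\frac1NE\,Y(t)\to\int_{\{\text{all }t_c>t\}}g\,d\pi_D .
\end{equation}
This implies the proposition. Indeed, take $A=\emptyset$ and let $D$ be a full
ball, each vertex other than the root being entered through its first particle.
Every ordered collision is the root of at most one embedding, and
$\nu_\ep\to\bar\nu$. So (\ref{claim}) expresses the vague convergence of
subprobability measures to a probability measure.

We prove (\ref{claim}) by induction on the number of vertices. By approximation
we may take $g=\prod_cg_c$. Since $Y(t)=0$ for large $t$, it suffices to
compute $EY(t-\delta)-EY(t)$ up to $CN\delta^2+o(N)$. A given collision, or a
given particle as a tail, occurs in a bounded number of embeddings. By Lemma
\ref{short} we may therefore treat all collisions and fresh contacts in the
window as isolated collisions. By Proposition \ref{chaos}(ii) we may disregard
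all cases in which a connected piece of the diagram above time $t$ has two
tails with fresh contacts.

Consider first the embeddings with all times above $t$. Lowering the level has
two effects. It multiplies each term by
$1+\delta\sum_\alpha\nu(p_\alpha)+O(\delta^2)$, and it removes the terms in
which a tail has a fresh contact. By (\ref{fact}) with $f=\psi'=1$, the terms
removed at $\alpha$ have the same expectation, up to $o(N)$, as all terms
multiplied by $\delta\nu(p_\alpha)$. The two effects cancel.

In the remaining embeddings exactly one vertex $c$ lies in the window. For two
isolated vertices in the window are not adjacent, and the path between two
nearest ones lies in a piece above $t$ having two tails with fresh contacts. No
edge of $D$ enters $c$. Removing $c$ leaves pieces $D_1,D_2$ at its outgoing
ports, possibly empty, and each nonempty piece acquires a new tail $\alpha_k$.
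Conversely, a fresh contact $(i,j)$ with embeddings of $D_1$ and $D_2$ attached
to $i$ and $j$ gives an embedding of $D$ at level $t-\delta$. The exceptions
are those already disregarded and those in which the two embeddings overlap,
which are negligible by Proposition \ref{chaos}(i).

Up to a factor $1+O(\delta)$ the corresponding term of $Y(t-\delta)$ is
$g_c\psi^1_i\psi^2_j$. Here $\psi^k=1$ if $D_k$ is empty. Otherwise $\psi^k$ is
the term of $Y(t)$ for $D_k$ with the test function
\[
\tilde g_k=e^{-\nu(p_{\alpha_k})(t_{\alpha_k}-t)}\prod_{c'\in D_k}g_{c'} .
\]
By the induction hypothesis $\bar\psi^k(p)M(p)dp$ converges weakly to the
marginal of $\tilde g_k1_{\{\text{all times}>t\}}\pi_{D_k}$ in $p_{\alpha_k}$.
The $\bar\psi^k$ are uniformly bounded, so their tensor product converges
weak-$*$. We insert the limits in (\ref{fact}) and compare with (\ref{pi}). Up
to $O(\delta^2)$ the result is the integral of $g\,d\pi_D$ over the set where
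$t_c$ is in the window and all other times exceed $t$. On the support of $g$,
two times lie in the window with $\pi_D$-measure $O(\delta^2)$. Summing over
$c$ and over $O(1/\delta)$ windows, and letting $\ep\to0$ and then
$\delta\to0$, we obtain (\ref{claim}).
\end{Proof}

We turn to the tangent dynamics. For a collision $c$ of $(i,j)$ and
$y\in\mathbb R^{dN}$, let $R_c$ exchange the $\omega$-components of $y_i$ and
$y_j$. Let $\Pi_cy$ be the orthogonal projection of $(y_i-y_j)/\sqrt2$ on
$u^\perp$. On $u^\perp$ define $W_c$ by
\[
z\cdot W_cz=2|u\cdot\omega|\,\Big|z-\frac{\omega\cdot z}{\omega\cdot u}\,u\Big|^2 .
\]
With $\cos\varphi=|u\cdot\omega|/|u|$, its eigenvalues are $2|u|/\cos\varphi$
and, $d-2$ times, $2|u|\cos\varphi$. Differentiation of the collision law,
cf.\ [ZBD, Eqs.\ (6), (7)], gives $\delta q\mapsto R_c\delta q$ and
$\delta p\mapsto R_c(\delta p+\ep^{-1}\Pi_c^*W_c\Pi_c\delta q)$. Hence a front
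$\delta p=\cB\,\delta q$ evolves by the case $\gamma=0$ of
\begin{equation}\label{ric}
\begin{aligned}
\dot\cB&=\gamma^2-\cB^2&&\text{between collisions},\\
\cB&\mapsto R_c(\cB+\ep^{-1}\Pi_c^*W_c\Pi_c)R_c&&\text{at a collision}.
\end{aligned}
\end{equation}

For $\gamma\ge0$ start (\ref{ric}) from $\cB=\gamma$ at time $-T$. The
evolution preserves the order of symmetric matrices, and $\cB\ge\gamma$. So the
solution increases with $T$. It is bounded by $\gamma+1/\tau$, where $\tau$ is
the time since the last collision in the system. The limit $\cB_\gamma(t)$ is a
stationary solution of (\ref{ric}). Sinai's formula for semi-dispersing
billiards, see [C1] and [C2], states that
\begin{equation}\label{sinai}
h=E\tr\cB_0 ,
\end{equation}
which is also the sum of the positive Lyapunov exponents. We have integrated
the formula over energy and total momentum. Note that $\cB_0$ vanishes on the
flow direction and on uniform translations.

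The purpose of $\gamma>0$ is to cut off the dependence on distant collisions.
At the root we define
\[
\Sigma^\ep_\gamma=\Pi\,(\cB_\gamma(0-)+\gamma)^{-1}\Pi^*\le\frac1{2\gamma}.
\]

\begin{Proposition}\label{abr}
For every $\gamma>0$,
\[
0\le\frac{2h}{N\nu_\ep}-\hat E\log\det\big(1+\ep^{-1}W\Sigma_\gamma^\ep\big)
\le\frac{2d\gamma}{\nu_\ep}.
\]
\end{Proposition}
\begin{Proof}
Since $\cB_0\ge0$, the matrix $\cB_0$ is a subsolution and $\cB_0+\gamma$ a
supersolution of (\ref{ric}). Comparison at finite $T$ gives
$\cB_0\le\cB_\gamma\le\cB_0+\gamma$. By (\ref{sinai}),
\[
h-\gamma dN\le E\tr(\cB_\gamma-\gamma)\le h .
\]
The stationary process $\log\det(\cB_\gamma+\gamma)$ has derivative
$-\tr(\cB_\gamma-\gamma)$ between collisions. At a collision it jumps by
$\log\det(1+\ep^{-1}W\Sigma^\ep_\gamma)$, which is $\hat P$-integrable. An
integrable increment of a stationary process has mean zero, and there are
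$N\nu_\ep/2$ collisions per unit time. Therefore
$E\tr(\cB_\gamma-\gamma)=\frac12N\nu_\ep\,
\hat E\log\det(1+\ep^{-1}W\Sigma^\ep_\gamma)$.
\end{Proof}

The matrix $\Sigma^\ep_\gamma$ has a variational description. Call
$y:[-T,0)\to\mathbb R^{dN}$ a {\it field} if it is $H^1$ between collisions and
$y(t_c+)=R_cy(t_c-)$. Equivalently, it is an $\mathbb R^d$-valued function on
the legs of the {\it past graph}, by which we mean the collision graph
restricted to negative times. For the solution of (\ref{ric}) started at $-T$
one has
\[
\frac d{dt}\,y\cdot\cB y=|\dot y|^2+\gamma^2|y|^2-|\dot y-\cB y|^2 .
\]
It follows that $y(0-)\cdot(\cB(0-)+\gamma)y(0-)$ is the minimum, for given
$y(0-)$, of
\begin{align}
\mathcal E_\gamma(y)={}&\int_{-T}^0(|\dot y|^2+\gamma^2|y|^2)\,dt
+\gamma|y(-T)|^2+\gamma|y(0-)|^2\nonumber\\
&+\frac1\ep\sum_{-T<t_c<0}\Pi_cy(t_c-)\cdot W_c\Pi_cy(t_c-).\label{en}
\end{align}
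Hence, for $z\in u^\perp$,
\begin{equation}\label{var}
z\cdot\Sigma_\gamma^\ep z=\lim_{T\to\infty}\sup_y
\big\{2z\cdot\Pi y(0-)-\mathcal E_\gamma(y)\big\}.
\end{equation}

The two incoming legs of the root, with durations $\tau_1$ and $\tau_2$, form
the first generation of the past graph. Their neighbours form the second, and
so on. Let $\Sigma_\gamma^{\ep,k}$ be defined by (\ref{var}) with $y$ supported
on the first $k$ generations. On the random tree we define $\Sigma^k_\gamma$,
$\gamma\ge0$, in the same way, except that the last sum in (\ref{en}) is
replaced by the constraints $\Pi_cy(t_c-)=0$. We put
$\Sigma_\gamma=\sup_k\Sigma^k_\gamma$ and $\Sigma=\Sigma_0$. Exchanging suprema
shows that $\Sigma_\gamma\uparrow\Sigma$ as $\gamma\downarrow0$.

The constraint at $c$ says that $y=\xi_c-\theta_cp$ at each of the four ports,
where $p$ is the momentum at the port and
$(\xi_c,\theta_c)\in\mathbb R^d\times\mathbb R$. Thus the collision is merely
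displaced in space and time. Let $c_1,c_2$ be the vertices which precede the
root. Minimizing along the legs and then over $y(0-)$, we find
\begin{align}
z\cdot\Sigma z=\frac{\tau_1+\tau_2}2|z|^2+\sup_{\xi,\theta}\Big\{
&\sqrt2\,z\cdot(\xi_{c_1}-\theta_{c_1}p-\xi_{c_2}+\theta_{c_2}p_*)\nonumber\\
&-\sum_{\ell=\{c,c'\}}\frac1{\tau_\ell}
\big|\xi_c-\xi_{c'}-(\theta_c-\theta_{c'})p_\ell\big|^2\Big\}.\label{Sigma}
\end{align}
The supremum is over finitely supported $(\xi,\theta)$. The sum is over the
legs with both ends at negative times which are connected to $c_1$ or $c_2$
through such legs.

\begin{Lemma}\label{conv}
For every $\gamma>0$,
$\hat E\log\det(\ep W^{-1}+\Sigma_\gamma^\ep)\to
\langle\log\det\Sigma_\gamma\rangle$, and the limit is finite.
\end{Lemma}
\begin{Proof}
Measure distances in the past graph by the duration of the legs, and let
$\chi=(1-\mathrm{dist}(\cdot,\text{root})/r)_+$. If $y$ is a field, so is
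$\chi y$, and it has the same values at the root. From $0\le\chi\le1$ and
$|\dot\chi|\le1/r$ we get
$\mathcal E_\gamma(\chi y)\le(1+1/\gamma r)^2\mathcal E_\gamma(y)$. Let
$G_{k,r}$ be the event that every non-backtracking path of $k$ legs from the
root is longer than $r$. On $G_{k,r}$ the field $\chi y$ is supported on the
first $k$ generations, so
\begin{equation}\label{sand}
\Sigma^{\ep,k}_\gamma\le\Sigma^\ep_\gamma
\le(1+1/\gamma r)^2\,\Sigma_\gamma^{\ep,k}.
\end{equation}

On the tree, the probability of $G_{k,r}$ tends to one as $k\to\infty$. Indeed,
the momentum of every leg has law $\nu M/\bar\nu$, and there are at most
$C3^k$ legs within $k$ steps. So with probability tending to one all of them
have $\nu(p)\le C\sqrt k$. Given such momenta, a path of $k$ legs has length at
most $r$ with probability at most $(Cr\sqrt k)^k/k!$, and there are at most
$C3^k$ paths.

Now fix $k$ and suppose that the ball of radius $k+1$ is a tree. After
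minimization along the legs, $\mathcal E_\gamma$ is a positive definite form in
finitely many variables, the values at the incoming ports. It depends
continuously on the marks, as long as no vertex other than the root has time
$0$. As $\ep\downarrow0$ with fixed marks, $\Sigma^{\ep,k}_\gamma$ decreases to
$\Sigma^k_\gamma$. The limit is continuous in the marks as well, as one sees in
the variables $(\xi,\theta)$. By Dini's theorem the convergence is locally
uniform. We apply Proposition \ref{tree} and (\ref{sand}), letting first
$\ep\to0$, then $k\to\infty$, then $r\to\infty$. This shows that
$\log\det(\ep W^{-1}+\Sigma^\ep_\gamma)$ converges in law to
$\log\det\Sigma_\gamma$.

To prove uniform integrability put $\tau=\min(\tau_1,\tau_2,1)$. In (\ref{var})
use multiples of the field $\pm(1+t/\tau)_+z$ on the two incoming legs of the
root. Together with $W\ge2|u\cdot\omega|$ this gives
\[
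\frac\tau{1+\gamma+\gamma^2}\le\ep W^{-1}+\Sigma^\ep_\gamma
\le\frac1{2|u\cdot\omega|}+\frac1{2\gamma}.
\]
By Lemma \ref{short}, $\hat P(\tau<s)\le Cs$. Moreover
$\int|u\cdot\omega|^{-1}db<\infty$. So the logarithms of both bounds have
bounded second moments.
\end{Proof}

\begin{Theorem}\label{main}
Let $d\ge2$. As $\ep=\rho a^d\to0$, uniformly in $L\ge1$,
\begin{equation}\label{res}
\frac hN=\frac{\nu_\ep}2\Big[(d-1)\log\frac1\ep+B_d+o(1)\Big].
\end{equation}
The constant is finite and is given by
\begin{equation}\label{Bd}
B_d=\big\langle\log\big[(2|u|)^{d-1}(\cos\varphi)^{d-3}\big]\big\rangle
+\langle\log\det\Sigma\rangle ,
\end{equation}
with $\Sigma$ defined by (\ref{Sigma}).
\end{Theorem}
\begin{Proof}
We have
\[
\log\det(1+\ep^{-1}W\Sigma_\gamma^\ep)
=(d-1)\log\frac1\ep+\log\det W+\log\det(\ep W^{-1}+\Sigma^\ep_\gamma).
\]
The mean $\hat E\log\det W$ tends to $\langle\log\det W\rangle$, which is the
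first term of (\ref{Bd}). Put
\[
S_\ep=\frac{2h}{N\nu_\ep}-(d-1)\log\frac1\ep-\langle\log\det W\rangle,
\qquad s_\gamma=\langle\log\det\Sigma_\gamma\rangle .
\]
By Proposition \ref{abr} and Lemma \ref{conv}, for every $\gamma>0$,
\begin{equation}\label{last}
s_\gamma\le\liminf S_\ep\le\limsup S_\ep\le s_\gamma+2d\gamma/\bar\nu .
\end{equation}
By monotone convergence $s_\gamma\uparrow\langle\log\det\Sigma\rangle$ as
$\gamma\downarrow0$. So (\ref{last}) shows that this number is finite and is
the limit of $S_\ep$. Since the sequence of systems was arbitrary, the
convergence is uniform in $L$.
\end{Proof}

In (\ref{res}) one may replace $\nu_\ep$ by $\bar\nu$. On a shell of fixed
energy and total momentum, both the entropy and the collision frequency are
proportional to the square root of the energy in the centre of mass frame.
Their ratio is therefore the same as for $P$, and (\ref{res}) holds for the
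microcanonical ensemble too, with its own collision frequency.

\begin{Corollary}
$B_d$ is the increasing limit of the finite-dimensional integrals obtained by
replacing $\Sigma$ with $\Sigma_0^k$ in (\ref{Bd}). Furthermore
\begin{equation}\label{bounds}
\Big\langle\log\frac{\tau_1+\tau_2}2\Big\rangle
<\frac{B_d-\langle\log\det W\rangle}{d-1}
\le1+\log\frac d{(d-1)\bar\nu}.
\end{equation}
\end{Corollary}
\begin{Proof}
The first assertion is monotone convergence, starting from
$\Sigma_0^1=\frac12(\tau_1+\tau_2)$. In (\ref{Sigma}) take $\xi_{c_1}=\kappa z$
and all other variables zero. The expression in braces is positive for small
$\kappa>0$ and $z\ne0$, which gives the strict lower bound. For the upper bound
use (\ref{last}) with $s_\gamma\le(d-1)\log(1/2\gamma)$ and
$\gamma=(d-1)\bar\nu/2d$.
\end{Proof}

The first approximation, $k=1$, is the expression proposed in [BDPD,
Eqs.\ (18)--(21)]. By (\ref{bounds}) it is strictly too small in every
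dimension, in agreement with the simulations reported there. The missing part
comes from the supremum in (\ref{Sigma}), that is, from the displacements of
the earlier collisions. We have not obtained a rate for the error in
(\ref{res}), which [BDPD] expect to be $O(\ep)$, and our argument gives the sum
of the positive Lyapunov exponents but not the individual ones.

\end{document}
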